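\documentclass[a4paper,12pt]{article}

\usepackage{amssymb,amsmath,amsthm,enumerate,cite}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{Symplectic balls in convex domains with a cyclic symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We prove that all normalized symplectic capacities coincide on convex bodies in $\C^2$ that are invariant under multiplication by $e^{2\pi i/k}$, for any $k\ge 4$. The case $k=4$ answers a question of Chaidez and Tanny. The optimal balls are obtained by constructing an integrable system inside the body.
\end{abstract}

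\section{Introduction and Results}

Ever since the non-squeezing theorem~\cite{gromov}, one of the basic measurements of a domain has been the size of the largest ball that embeds in it symplectically. For convex domains it was long conjectured that this size equals the least action of a closed characteristic on the boundary, which would imply Viterbo's volume-capacity inequality~\cite{viterbo}. Haim-Kislev and Ostrover~\cite{hko} disproved both statements, and asked how much symmetry is needed to restore them.

\medskip

The equality is known in the presence of certain continuous symmetries: for convex domains invariant under the Hopf action and for monotone toric domains~\cite{ghr}, and for dynamically convex domains in $\C^2$ with a Hopf-type circle symmetry~\cite{mrv}. It also holds near the ball~\cite{edtmair} and for symmetric polar products~\cite{openai}. For finite groups much less is known. Chaidez and Tanny~\cite{ct} recently proved the volume inequality for convex bodies in $\R^4$ invariant under the quaternion group of order eight, and asked whether the optimal ball embeds in such bodies~\cite[Question 26]{ct}. For bodies that are only invariant under multiplication by $i$, they obtained the volume inequality conditionally, and the known comparison of capacities loses a factor of $4/\pi$~\cite{ghr}. In this paper we settle the embedding question for these bodies, and for all scalar symmetries of higher order. We begin with some notation.

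\medskip

Equip $\C^2$ with the form $\omega_0=d\lambda_0$, where $\lambda_0=\frac12\sum_j(x_jdy_j-y_jdx_j)$. Write $\hookrightarrow$ for a symplectic embedding, and let $B(a)=\{\pi|z|^2\le a\}$ and $Z(a)=\{\pi|z_1|^2\le a\}$. The Gromov width, or symplectic inner radius, and the cylindrical capacity of $K\subset\C^2$ are
\[c_G(K)=\sup\{a\mid B(a)\hookrightarrow K\},\qquad c_Z(K)=\inf\{a\mid K\hookrightarrow Z(a)\}.\]
Every normalized capacity lies between the two. We denote by $c(K)$ the Ekeland--Hofer--Zehnder capacity of a convex body $K$. If $\partial K$ is smooth, it is the least action $\int_\gamma\lambda_0$ of a closed characteristic, and a closed characteristic attaining it is called a \emph{systole}. Finally, set $\zeta=e^{2\pi i/k}$, and call $K$ \emph{$k$-symmetric} if $\zeta K=K$.

\begin{thm}\label{thm:main}
Let $k\ge4$, and let $K\subset\C^2$ be a $k$-symmetric convex body. Then
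\[c_G(K)=c(K)=c_Z(K).\]
In particular, all normalized symplectic capacities agree on $K$.
\end{thm}

The second equality holds for all convex bodies in $\C^2$ by~\cite{aek}. The new statement is the first one. The quaternion group in~\cite{ct} contains the complex structure, so the case $k=4$ answers their question affirmatively. Comparing volumes, we also get the inequality that was conditional in~\cite{ct}.

\begin{cor}\label{cor:vol}
If $k\ge 4$ and $K\subset \C^2$ is a $k$-symmetric convex body, then $c(K)^2\le 2\,{\rm Vol}(K)$.
\end{cor}

\begin{remark}
For any norm on $\R^2$ and any $1\le p<\infty$, the Lagrangian sum $\{(\mathbf x,\mathbf y)\mid \|\mathbf x\|^p+\|\mathbf y\|^p\le1\}$ is $4$-symmetric. For the Euclidean norm these are the domains whose inner radius was computed by Ostrover and Ramos~\cite{or}. Theorem~\ref{thm:main} identifies the inner radius for every norm.
\end{remark}

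\subsection{An integrable model inside the domain}

The method of~\cite{or} is to observe that the characteristic flow is integrable, to pass to action-angle coordinates, and to find the ball in the resulting toric model. Our proof also involves an integrable system. However, a finite symmetry provides no first integral, so the integrable system has to be manufactured. We do this by lowering the boundary of the domain until all of its characteristics close up. For a star-shaped domain with boundary $Y$, we write $\alpha=\lambda_0|_Y$.

\begin{thm}\label{thm:model}
Let $k\ge4$, let $K\subset\C^2$ be smooth, uniformly convex and $k$-symmetric, and let $\kappa>1$. There exist a smooth star-shaped domain $X\subset\kappa K$, a compact set $N\subset Y=\partial X$, and a $1$-form $\vartheta$ on $Y$ with $\vartheta\wedge d\alpha>0$ and $d\vartheta=0$ on $N$, with the following property.

For every $\epsilon>0$ there is a smooth function $u\le\epsilon$ supported in $N$ such that, for $\alpha'=\alpha+u\vartheta$, the kernel of $d\alpha'$ is spanned by the generator $V$ of a free circle action, $\vartheta(V)>0$, and the integral of $\alpha'$ over each orbit is $c(K)$.
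\end{thm}

The proof has two steps. First we find coordinates in which the flow on a surface of section becomes a Hamiltonian system that is convex in the momentum. Then we smooth the minimal action function of this system, and use it as a generating function for a periodic flow.

Several of the ingredients have precedents. Surfaces of section and generating functions were used near the ball by Abbondandolo, Bramham, Hryniewicz and Salom\~ao~\cite{abhs} for the volume inequality, and by Edtmair~\cite{edtmair} for embeddings. The crossing property of minimizers belongs to the variational theory of twist maps (see~\cite{moser}), and a property of this kind underlies Ivanov's proof of Pu's inequality~\cite{ivanov}, on which~\cite{ct} relies. Smoothing subsolutions by convolution is standard in weak KAM theory~\cite{fs}.

\subsection{The role of the symmetry}

It matters that the symmetry is scalar. The counterexample of~\cite{hko} is a Lagrangian product of two regular pentagons, and so is invariant under a unitary map with eigenvalues $e^{\pm2\pi i/5}$. The bound $k\ge4$ enters through the inequality $k/2\ge2$ in Lemma~\ref{lem:line}. Our argument does not settle the cases $k=2,3$, nor any case in higher dimension.

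\vskip 4pt
\noindent{\bf Structure of the paper:} In Section~\ref{sec:systole} we put a neighborhood of a systole in toric form. In Section~\ref{sec:twist} we construct the coordinates mentioned above, and in Section~\ref{sec:gen} the periodic flow. Theorems~\ref{thm:model} and~\ref{thm:main} are proved in Section~\ref{sec:proofs}.

\section{Systoles and toric neighborhoods}\label{sec:systole}

Angles take values in $\R/\Z$, and rotation is measured in full turns. If $Y$ is a star-shaped hypersurface and $h>0$ is a function on it, then $h\alpha$ is the contact form of the hypersurface $\{\sqrt{h(x)}\,x\mid x\in Y\}$. Thus radial projection identifies the contact structures $\xi=\ker\alpha$ of all such hypersurfaces. We identify $\xi$ with the quotient of $TY$ by the characteristic direction, and orient it by $d\alpha$. It has a global framing, unique up to homotopy.

We use the following results. Parts (a) and (c) are due to Abbondandolo, Edtmair and Kang~\cite{aek}. Part (b) follows from Ekeland's work~\cite{ekeland}, as recalled in~\cite{aek}.

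\begin{thm}\label{thm:aek}
Let $\gamma$ be a systole of a smooth uniformly convex domain in $\C^2$.
\begin{enumerate}[(a)]
\item $\gamma$ bounds a disc-like global surface of section. In particular, it is unknotted and has self-linking number $-1$.
\item $\gamma$ has Conley--Zehnder index $3$. In particular, if it is nondegenerate, its rotation number in the global framing lies in $(1,2)$.
\item For every convex body $K\subset\C^2$ one has $c_Z(K)=c(K)$.
\end{enumerate}
\end{thm}

The next two lemmas are also known, and we include the short proofs. The first goes back to Akopyan and Karasev~\cite{ak}. For the second, see~\cite{hwz,ch}.

\begin{lemma}\label{lem:sym}
A smooth uniformly convex $k$-symmetric domain $K$ has a systole $\gamma:\R/\Z\to\partial K$ with $\gamma(t+1/k)=\zeta\gamma(t)$.
\end{lemma}

\begin{proof}
By Clarke's principle~\cite{clarke}, the systoles are, up to translation, dilation and reparametrization, the loops $z$ that maximize the symplectic area among loops of given length $\int h_K(-i\dot z)\,dt$, where $h_K$ is the support function. Cut a maximizer of area $\mathcal A$ into $k$ arcs of equal length. Let $d_j$ be the chord of the $j$-th arc, and $a_j$ the area of this arc closed up by its chord. By the discrete Fourier transform, the polygon formed by the chords has area at most $\frac14\cot\frac\pi k\sum|d_j|^2$. Hence, for some $j$,
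\[k\left(a_j+\tfrac14\cot\tfrac\pi k\,|d_j|^2\right)\ge \mathcal A.\]
Translate this arc so that it runs from a point $z$ to $\zeta z$. Its images under the powers of $\zeta$ form an invariant loop of the original length, whose area is the left-hand side. This loop is therefore a maximizer. A point of $\partial K$ is determined by its outer normal, so the corresponding systole is invariant as well.
\end{proof}

\begin{lemma}\label{lem:rot}
On the boundary of a smooth uniformly convex domain, there is a global framing of $\xi$ in which the linearized flow turns every line with positive angular speed.
\end{lemma}

\begin{proof}
Let $H$ be the square of the gauge function, $Q$ its Hessian, and $\nu$ the outer unit normal. Complete $i$ to quaternion units $i,j,j'=ij$, and use the framing $(j\nu,j'\nu)$. Along the flow $\dot z=i\nabla H$ one has $\dot\nu=Qi\nu-\langle Qi\nu,\nu\rangle\nu$. Let $v$ solve $\dot v=iQv$ and be tangent to the boundary. Write $v=a\,i\nu+e$, where $e=p\,j\nu+q\,j'\nu$. Substitution gives
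\[p\dot q-q\dot p=\langle Qe,e\rangle+|e|^2\langle Qi\nu,i\nu\rangle,\]
which is positive for $e\ne0$.
\end{proof}

\begin{prop}\label{prop:tube}
Let $K$ and $\kappa$ be as in Theorem~\ref{thm:model}, and set $c=c(K)$. There are a smooth $k$-symmetric star-shaped domain $X\subset\kappa K$, and a closed characteristic $\gamma\subset Y=\partial X$, unknotted and of self-linking number $-1$, such that:
\begin{enumerate}[(a)]
\item $\gamma=\{\rho=0\}$ is the core of a solid torus $U=\{\rho\le r_0\}\subset Y$ on which
\[\alpha=f(\rho)\,d\phi_1+\rho\,d\phi_2 .\]
Here $(\rho,\phi_2)$ are polar coordinates transverse to $\gamma$, and $\zeta$ adds $1/k$ to both angles. One has $f(0)=c$, the slope $\sigma=-f'$ takes values in $(0,1]$, and $\sigma=1$ on an interval $[0,r_1]$.
\item There is a map $\theta:Y\setminus\gamma\to\R/\Z$ with positive derivative along the flow, such that $\theta=\phi_2$ on $U\setminus\gamma$ and $\theta\circ\zeta=\theta+1/k$.
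\item Every closed characteristic on $Y$ has action at least $c$.
\item Near $Y\setminus{\rm int}\,U$, the hypersurface $Y$ coincides with the boundary of a smooth uniformly convex domain.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\gamma\subset\partial K$ be the systole from Lemma~\ref{lem:sym}.

\emph{Coordinates near $\gamma$.} Two disjoint knots on which $\zeta$ acts as the shift by $1/k$ have linking number $1$ modulo $k$. Indeed, they are equivariantly homotopic to two Hopf fibers, and crossing changes occur $k$ at a time. Hence $\gamma$ has a $\zeta$-invariant framing with linking number $1$. Apply the neighborhood theorem for transverse knots in $\partial K/\langle\zeta\rangle$, and rescale the transverse variable. This gives coordinates $(t,z)\in\R/\Z\times\C$ realizing this framing, in which $\zeta(t,z)=(t+1/k,z)$ and
\[\alpha=F(t,z)\,dt+\lambda_0(z),\qquad F=c+O(|z|^2).\]

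\emph{Making the flow linear.} Multiply $\alpha$ by $1+\epsilon q$, where $q\ge0$ is invariant and equals $|z|^2$ near $\gamma$. For small $\epsilon>0$ we obtain a uniformly convex domain $K_1\supset K$. The curve $\gamma$ is a closed characteristic of $K_1$ of action $c$, and hence a systole, by monotonicity of the capacity. The perturbation shifts the discrete spectrum of the asymptotic operator of $\gamma$ by a constant. So $\gamma$ is nondegenerate for small $\epsilon>0$.

By Theorem~\ref{thm:aek}, the rotation number of $\gamma$ in the global framing is $1+\tau$ with $0<\tau<1$, and in our framing it is $\tau-1$. The linearized flow over the interval $0\le t\le 1/k$ thus has rotation number in $(-1/k,0)$, and so is elliptic. After rescaling $z$ again, and a $1/k$-periodic linear symplectic change $z\mapsto M(t)z$, the contact form of $K_1$ has the above shape with $F=c+(1-\tau)\pi|z|^2+O(|z|^3)$. Set
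\[g=\bigl(F-(1-\tau)\pi|z|^2\bigr)/c=1+O(|z|^3).\]
In the coordinate $z/\sqrt g$, which we again call $z$, this form equals $g\,\alpha_E$, where
\[\alpha_E=\bigl(c+(1-\tau)\pi|z|^2\bigr)dt+\lambda_0(z).\]

Now multiply by $g^{-\chi(|z|/r)}$, where $\chi$ is a cut-off function equal to $1$ near $0$. This factor is $1+O(r)$ in the $C^2$-norm and $1+O(|z|^3)$ pointwise. For small $r$ we therefore get a uniformly convex $k$-symmetric domain $K_2$ with $K\subset K_2\subset\kappa K$. As before, $\gamma$ is a systole of $K_2$. With $\rho=\pi|z|^2$, $\phi_1=t$ and $\phi_2=t+\frac1{2\pi}\arg z$, the contact form of $K_2$ is
\[(c-\tau\rho)\,d\phi_1+\rho\,d\phi_2\]
on a tube $U=\{\rho\le r_0\}$. The curves on which $\rho$ and $\phi_2$ are constant have linking number $0$ with $\gamma$.

\emph{The map $\theta$.} Extend $d\phi_2$ to a closed $\zeta$-invariant form $\vartheta_0$ on $\partial K_2\setminus\gamma$ representing the linking number with $\gamma$. The complement of ${\rm int}\,U$ is compact and invariant under the Reeb flow $\psi_t$. On it, the return times to the surface of section of Theorem~\ref{thm:aek}(a) are bounded. So for large $T$ the integral of $\vartheta_0$ over every orbit segment of duration $T$ is positive. As in~\cite{fried}, the average $\frac1T\int_0^T\psi_t^*\vartheta_0\,dt$ is then positive on the Reeb field. It is closed, $\zeta$-invariant, and equal to $d\phi_2$ on $U\setminus\gamma$. Let $\theta$ be its primitive extending $\phi_2$.

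\emph{Making the flow periodic near $\gamma$.} Choose a smooth $f\le c-\tau\rho$ as in (a), with equality near $\rho=r_0$. This is possible since $0<\tau<1$. The cone over $U$ carries the Liouville form $\rho_1d\phi_1+\rho_2d\phi_2$. Replace the hypersurface $\rho_1=c-\tau\rho_2$ in it by $\rho_1=f(\rho_2)$, and call the resulting domain $X\subset K_2$. We transport $\theta$ to $Y$ radially. Then (a), (b) and (d) hold.

Closed characteristics outside $U$ are those of $K_2$. A closed characteristic in $U\setminus\gamma$ has winding numbers $(m_1,m_2)$ with $m_2/m_1=\sigma\le1$. Its action is $m_1f(\rho)+m_2\rho\ge f(\rho)+\rho\ge c$. This proves (c).
\end{proof}

\section{Twist coordinates}\label{sec:twist}

We keep the notation of Proposition~\ref{prop:tube}, and put $P=1/k$. Let
\[N=Y\setminus\{\rho<r_1/2\},\qquad C=\{r_1/2\le\rho\le r_1\}.\]
We call $C$ the \emph{collar}. Since $\gamma$ is unknotted, $N$ is a solid torus, and the fibers of $\theta:N\to\R/\Z$ are discs. We call them \emph{pages}, and identify their tangent planes with $\xi$. Let $V_0$ be the characteristic vector field on $N$, normalized by $d\theta(V_0)=1$.

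On $N\cap U$ we use the coordinates $\theta$ and $w=\sqrt{f(\rho)/\pi}\;e^{2\pi i(\phi_1-\phi_2)}$. In them, $\zeta(\theta,w)=(\theta+P,w)$, and the flow is
\begin{equation}\label{eq:w}
\dot w=2\pi i\,(\sigma^{-1}-1)\,w .
\end{equation}
The boundary of $N$ is a torus $|w|=R$. In the collar $w$ is constant along the flow, and
\begin{equation}\label{eq:collar}
\alpha=f(\rho)\,d(\phi_1-\phi_2)+c\,d\theta .
\end{equation}
The constant framing of the $w$-plane extends over a page. Hence it extends to a $\zeta$-invariant framing of $\xi$ on $N$. From now on, angles of lines refer to this framing.

\begin{lemma}\label{lem:turn}
There are $\delta_0,C_0>0$ such that over any time interval of length $t$, the linearized flow of $V_0$ turns every line by at least $(\delta_0-2)t-C_0$.
\end{lemma}

\begin{proof}
On $N\cap U$, by~\eqref{eq:w}, the flow preserves the direction $iw$ and turns it by a nonnegative amount. So every line turns by at least $-1/2$.

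For the other orbits we compare our framing with the global one. Their difference is a map $N\to\R/\Z$, homotopic to a multiple of $\theta$. To find the multiple, consider a closed orbit in the collar. In our framing the linearized flow along it is the identity. This orbit is homotopic to $\gamma$ through the closed orbits filling $\{\rho\le r_1\}$. Along $\gamma$ the linearized flow makes $\sigma(0)=1$ turn in the Seifert framing, and hence $2$ turns in the global framing, as the self-linking number is $-1$.

It follows that the turning in our framing equals the turning in the global framing minus $2t$, up to a bounded error. Outside $U$ the latter turning is at least $\delta_0t$ for some $\delta_0>0$, by Lemma~\ref{lem:rot} and compactness.
\end{proof}

Let $\beta(x,a)$ be the angular speed with which the linearized flow turns the line of angle $a$ at $x\in N$. It is $\frac12$-periodic in $a$. We say that a line field tangent to the pages, with angle function $a$, is \emph{twisted} if $V_0\cdot a<\beta(x,a)$ everywhere.

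\begin{lemma}\label{lem:line}
There is a smooth $\zeta$-invariant twisted line field on $N$ whose angle is $-k\theta/2$ near $\partial N$.
\end{lemma}

\begin{proof}
We look for the angle in the form $a=b-k\theta/2$, where $b:N\to\R$ is $\zeta$-invariant. The condition becomes
\begin{equation}\label{eq:b}
V_0\cdot b<\beta'(x,b):=\beta(x,b-k\theta/2)+k/2 ,
\end{equation}
and $\beta'$ is well defined and $\zeta$-invariant. Since $k/2\ge2$, Lemma~\ref{lem:turn} shows that solutions of $\dot b=\beta'$ along orbits satisfy $b(t)-b(0)\ge\delta_0t-C_0$. We can therefore choose $t_0$, and then a small $\epsilon>0$, such that every solution of
\begin{equation}\label{eq:slow}
\dot b=\beta'(x,b)-\epsilon
\end{equation}
with $b(0)=0$ is positive on $[t_0,t_0+1]$.

Let $b_t(x)$ be the value at $x$ of the solution of~\eqref{eq:slow} that vanished $t$ units of time earlier. The function $b_*=\min_{0\le t\le t_0}b_t$ is Lipschitz and $\zeta$-invariant. The flow of~\eqref{eq:slow} preserves order, so in time $h\in[0,1]$ it takes the graph of $b_*$ to the graph of $\min_{h\le t\le t_0+h}b_t$. This function is at least $b_*$, because $b_t>0=b_0$ for $t_0\le t\le t_0+1$. Hence $V_0\cdot b_*\le\beta'(x,b_*)-\epsilon$ almost everywhere. This inequality is linear in the derivative, so mollifying $b_*$ gives a smooth invariant solution $b$ of~\eqref{eq:b} outside an arbitrarily thin neighborhood of $\partial N$.

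In the collar $\beta'=k/2$ and $V_0\cdot\rho=0$. So~\eqref{eq:b} remains true if we multiply $b$ by a function of $\rho$ with values in $[0,1]$ that vanishes near $\partial N$ and equals $1$ outside the collar.
\end{proof}

Let $\widetilde N$ be the cover of $N$ on which $\theta$ is real valued, and let $T$ be the lift of $\zeta$ with $\theta\circ T=\theta+P$.

\begin{prop}\label{prop:coord}
There are smooth functions $y,\eta,G,S$ on $\widetilde N$ such that
\[\alpha=\eta\,dy-G\,d\theta+dS,\]
and the following hold.
\begin{enumerate}[(a)]
\item $T$ preserves $G$ and $S$, and changes the signs of $y$ and $\eta$.
\item $(\theta,y,\eta)$ is a diffeomorphism onto a set
\[\Omega=\{|y|\le R,\ \eta_-(\theta,y)\le\eta\le\eta_+(\theta,y)\}.\]
The functions $\eta_\pm$ are continuous, are smooth for $|y|<R$, and agree exactly when $|y|=R$.
\item $G_{\eta\eta}>0$.
\item An orbit in $\partial\Omega$ with $y(\theta_1)=\pm R$ stays on one of the two graphs $\eta=\eta_\pm$ during $[\theta_1,\theta_1+P]$, and has $y(\theta_1+P)=\mp R$.
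\end{enumerate}
\end{prop}

\begin{proof}
Near $\partial\widetilde N$ put $y_0={\rm Im}(we^{\pi ik\theta})$. There the line field of Lemma~\ref{lem:line} is tangent to the parallel chords $y_0={\rm const}$. So on each page it is tangent to the boundary only at the two \emph{tips} $y_0=\pm R$, and these tangencies are external. The line field has no singularities. By the Poincar\'e--Bendixson theorem, each leaf other than the tips is an arc joining the two open half circles between the tips.

Define $y$ on a leaf as the average of the values of $y_0$ at its two ends. Both values are increasing functions of one another, and $y=y_0$ near the tips. Hence $y$ is a submersion on each page, its level sets are the leaves, and $y\circ T=-y$.

Choose a $T$-invariant metric that is Euclidean in $w$ on the pages near the boundary. Let $S(x)$ be the integral of $\alpha$ along the leaf from its midpoint to $x$. Then $S$ is smooth and $T$-invariant. The form $\alpha-dS$ vanishes on the leaves, so it equals $\eta\,dy-G\,d\theta$ for smooth functions $\eta$ and $G$, and (a) holds. On a page, $d\eta\wedge dy=d\alpha$ is a positive area form. Thus $\eta$ is strictly monotone along the leaves, which gives (b).

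The flow is $\dot y=G_\eta$, $\dot\eta=-G_y$. It turns the direction $\partial_\eta$ of the leaves positively exactly when $G_{\eta\eta}>0$. So (c) says that the line field is twisted. Finally, (d) holds because $w$ is constant along boundary orbits, while the tips make half a turn in time $P$.
\end{proof}

\section{Generating functions and a periodic flow}\label{sec:gen}

We now work in $\Omega$, and write $\Omega_\theta$ for its slice at time $\theta$. The \emph{action} of an orbit segment is $\int\eta\,dy-G\,d\theta$. An orbit is \emph{antiperiodic} if $(y,\eta)(\theta+P)=-(y,\eta)(\theta)$. Such an orbit covers a closed characteristic, whose action is $k$ times the action over $[0,P]$. So Proposition~\ref{prop:tube}(c) and~\eqref{eq:collar} give:
\begin{equation}\label{eq:hyp}
\begin{minipage}{0.82\textwidth}
Every antiperiodic orbit has action at least $c/k$ over $[0,P]$. Every orbit in the collar is antiperiodic, with action exactly $c/k$.
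\end{minipage}
\end{equation}
The goal of this section is the following statement.

\begin{prop}\label{prop:periodic}
For every $\epsilon>0$ there is a smooth $T$-invariant function $G'\ge G-\epsilon$ on $\Omega$, equal to $G$ near $\partial\Omega$, all of whose orbits are antiperiodic with action $c/k$.
\end{prop}

\subsection{The minimal action}

For $|y|\le R$ and $v\in\R$ define the continuous Lagrangian
\[L(\theta,y,v)=\max_{\eta_-\le\eta\le\eta_+}\bigl(\eta v-G(\theta,y,\eta)\bigr).\]
By convexity of $G$, along an orbit the maximum is attained at its momentum. So $\int L$ is the action of the orbit. Near the $1$-jet of an orbit in the interior of $\Omega$, the function $L$ is smooth and $L_{vv}>0$.

\begin{lemma}\label{lem:min}
Every Lipschitz curve $y:[0,P]\to[-R,R]$ with $y(P)=-y(0)$ satisfies $\int_0^PL\,d\theta\ge c/k$.
\end{lemma}

\begin{proof}
Extend curves to $\R$ by $y(\theta+P)=-y(\theta)$. Suppose first that $y$ is absolutely continuous and $|y(\theta_1)|=R$ for some $\theta_1$. By~\eqref{eq:collar}, $\alpha$ is closed on $\partial N$. Hence there are $C^1$ functions $S_\pm$ on the strip $|y|\le R$ with
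\[dS_\pm=\eta_\pm\,dy-G(\theta,y,\eta_\pm)\,d\theta .\]
By the definition of $L$, its integral over $[\theta_1,\theta_1+P]$ is at least the increment of either $S_+$ or $S_-$. By Proposition~\ref{prop:coord}(d), one of these increments is the action $c/k$ of the boundary orbit with the same endpoints.

For the general case we approximate $L$. Extend $G_{\eta\eta}$ to a smooth positive $T$-invariant function on $\{|y|\le R\}$ that is constant for large $|\eta|$. Integrating twice in $\eta$, starting from the midpoints of the leaves, gives an extension $\overline G$ of $G$. Let $\chi$ be a smooth convex function on $\R$, vanishing exactly on $(-\infty,0]$ and quadratic near $+\infty$. Set
\[G_j=\overline G+j\chi(\eta-\eta_+)+j\chi(\eta_--\eta).\]
The Legendre transforms $L_j$ of $G_j$ are continuous, are smooth for $|y|<R$, grow quadratically in $v$, and decrease to $L$. It suffices to prove the inequality for each $L_j$.

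By the direct method, $\int_0^PL_j$ has a minimizer among antiperiodic curves in the strip. If it touches $|y|=R$, we are done by the first paragraph, since $L_j\ge L$. Otherwise it is the projection of an antiperiodic orbit of $G_j$. As $\Omega$ is invariant, this orbit lies in $\Omega$, or always has $\eta>\eta_+$, or always has $\eta<\eta_-$. The last two regions are exchanged by $T$, so neither contains an antiperiodic orbit. Thus the orbit lies in $\Omega$, and~\eqref{eq:hyp} applies.
\end{proof}

For $\theta>0$ and $x,y\in(-R,R)$, let $A(\theta,x,y)$ be the infimum of $\int_0^\theta L$ over Lipschitz curves in $[-R,R]$ from $x$ to $y$. It is locally bounded, since $\int L$ dominates the increment of $S_+$. It is upper semicontinuous, since competitors can be perturbed. We need two inequalities. Appending a segment to a competitor gives, for small $h>0$,
\begin{equation}\label{eq:sub}
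A(\theta+h,x,y+hv)-A(\theta,x,y)\le\int_0^hL(\theta+t,y+tv,v)\,dt .
\end{equation}
Next, if $x<x'$ and $y<y'$, then a curve from $x$ to $y'$ meets every curve from $x'$ to $y$. Exchanging their tails gives
\begin{equation}\label{eq:monge}
A(\theta,x,y)+A(\theta,x',y')\le A(\theta,x,y')+A(\theta,x',y).
\end{equation}
Both inequalities behave well under convolution, and this is what will allow us to smooth $A$.

For an orbit starting at $(y,\eta)=(x,\eta^0)$ at time $0$, put $\Lambda_\theta(x,\eta^0)=(x,y(\theta))$. Let $C^\circ$ be the interior of the collar in $\Omega_0$.

\begin{lemma}\label{lem:collar}
For $0<\theta<P$, the map $\Lambda_\theta$ embeds $C^\circ$ in $(-R,R)^2$. On the image, $A$ is the action of the corresponding orbit. Hence it is smooth there, and
\[A_x=-\eta^0,\qquad A_y=\eta(\theta),\qquad A_{xy}<0,\qquad \partial_\theta A+G(\theta,y,A_y)=0 .\]
\end{lemma}

\begin{proof}
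By~\eqref{eq:hyp} and Lemma~\ref{lem:min}, these orbits minimize $\int_0^PL$ among antiperiodic curves. So all their subarcs are minimizing, which identifies $A$. By Jacobi's necessary condition there is no point conjugate to $0$ in $(0,P)$. Thus $\partial y(\theta)/\partial\eta^0\ne0$, and this derivative is positive because it is so for small $\theta$.

Suppose two of the orbits have the same $y$-coordinate at times $0$ and $\theta$. Switching from one to the other at time $\theta$ gives another minimizer. By the Weierstrass--Erdmann condition its momentum is continuous, so the two orbits coincide. The formulas follow from the first variation of the action.
\end{proof}

\subsection{Smoothing the minimal action}

Let $D_0\subset\Omega_0$ be the disc bounded by a circle $|w|={\rm const}$ in $C^\circ$, and let $D_\theta$ be its image under the flow. Note that $D_P=-D_0$. For $0<\theta<P$, let $\Pi_\theta\subset(-R,R)^2$ be the closed disc bounded by $\Lambda_\theta(\partial D_0)$. The map $\Lambda_\theta$ takes the inner side of $\partial D_0$ to the inner side of $\partial\Pi_\theta$. This is seen at a point where $x$, which $\Lambda_\theta$ preserves, is maximal.

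Call a smooth function $W$ on $\Pi_\theta$ \emph{admissible} if $W_{xy}<0$ and $W=A(\theta,\cdot,\cdot)$ near $\partial\Pi_\theta$. Admissible functions form a convex set. For admissible $W$, the maps
\[(x,y)\mapsto(x,-W_x),\qquad (x,y)\mapsto(y,W_y)\]
are local diffeomorphisms. By Lemma~\ref{lem:collar}, they take an inner neighborhood of $\partial\Pi_\theta$ diffeomorphically onto inner neighborhoods of $\partial D_0$ and $\partial D_\theta$, respectively. By a degree argument, they are diffeomorphisms onto $D_0$ and $D_\theta$. So $W$ generates a diffeomorphism
\begin{equation}\label{eq:gen}
D_0\to D_\theta,\qquad (x,-W_x)\mapsto(y,W_y),
\end{equation}
which agrees with the flow of $G$ near the boundary.

\begin{proof}[{\bf Proof of Proposition~\ref{prop:periodic}}]
We construct admissible functions on three time intervals and then interpolate between them.

\emph{Near $\theta=0$ and $\theta=P$.} Since $G_{\eta\eta}>0$, there is $\delta\in(0,P/6)$ such that $\Lambda_\theta$ is a local diffeomorphism on all of $\Omega_0$ for $0<\theta\le3\delta$. By the degree argument above, it maps a neighborhood of $D_0$ diffeomorphically onto a neighborhood of $\Pi_\theta$. Let $A^+(\theta,x,y)$ be the action of the corresponding orbit from $(0,x)$ to $(\theta,y)$.

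In the same way, decreasing $\delta$ if necessary, for $P-3\delta\le\theta<P$ the orbits ending near $D_P$ are parametrized by the points $(x,y)=(-y(P),y(\theta))$ of a neighborhood of $\Pi_\theta$. Here we use that this map agrees with $\Lambda_\theta$ on the collar orbits, which are antiperiodic. Let $A^-(\theta,x,y)$ be $c/k$ minus the action of the corresponding orbit over $[\theta,P]$.

Both $A^\pm$ agree with $A$ near $\partial\Pi_\theta$, and their mixed derivatives do not vanish. So they are admissible. They solve $\partial_\theta A^\pm+G(\theta,y,A^\pm_y)=0$. Moreover,
\begin{equation}\label{eq:order}
A\le A^+\qquad\text{and}\qquad A\ge A^-
\end{equation}
wherever these are defined. The first inequality holds by the definition of $A$, and the second by Lemma~\ref{lem:min}.

\emph{The middle interval.} Consider the compact set
\[\mathcal P=\{(\theta,x,y)\mid\delta\le\theta\le P-\delta,\ (x,y)\in\Pi_\theta\}.\]
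Choose a smooth function $\mu:\mathcal P\to[0,1]$ that vanishes near the boundaries $\partial\Pi_\theta$, and such that the support of $1-\mu$ lies in the open set where Lemma~\ref{lem:collar} applies. Let $A_r$ be the convolution of $A$, in all three variables, with a nonnegative mollifier of radius $r$. Set
\[\widetilde A=(1-\mu)A+\mu\,(A_r-r\,xy).\]
Below, $o(1)$ denotes a quantity that tends to $0$ uniformly as $r\to0$.

On the support of $1-\mu$, the function $\widetilde A$ converges smoothly to $A$. There, $\widetilde A_{xy}<0$ for small $r$. Off this support,~\eqref{eq:monge} gives $\widetilde A_{xy}\le-r$. So $\widetilde A(\theta,\cdot,\cdot)$ is admissible for small $r$, and in particular $(\theta,y,\widetilde A_y)\in\Omega$. We claim that
\begin{equation}\label{eq:hj}
\partial_\theta\widetilde A+G(\theta,y,\widetilde A_y)\le o(1).
\end{equation}
On the support of $1-\mu$ this follows from Lemma~\ref{lem:collar}. Off it, convolve~\eqref{eq:sub}, divide by $h$, and let $h\to0$. Since $L$ is uniformly continuous on compact sets, we get
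\[\partial_\theta\widetilde A+v\widetilde A_y\le L(\theta,y,v)+o(1)\qquad\text{for all }|v|\le\max_\Omega|G_\eta| .\]
For $v=G_\eta(\theta,y,\widetilde A_y)$ one has $L=v\widetilde A_y-G(\theta,y,\widetilde A_y)$, and~\eqref{eq:hj} follows. Also, by~\eqref{eq:order} and the continuity of $A^\pm$,
\begin{equation}\label{eq:order2}
\widetilde A\le A^++o(1)\ \text{ for }\theta\le2\delta,\qquad \widetilde A\ge A^--o(1)\ \text{ for }\theta\ge P-2\delta .
\end{equation}

\emph{Interpolation.} Let $\chi_+(\theta)$ decrease from $1$ to $0$ within $(\delta,2\delta)$, and let $\chi_-(\theta)$ increase from $0$ to $1$ within $(P-2\delta,P-\delta)$. For $0<\theta<P$ define
\[W=\chi_+A^++(1-\chi_+-\chi_-)\widetilde A+\chi_-A^- .\]
Each $W(\theta,\cdot,\cdot)$ is admissible. By the convexity of $G$ in $\eta$, and by~\eqref{eq:hj} and~\eqref{eq:order2},
\[\partial_\theta W+G(\theta,y,W_y)\le o(1)+\chi_+'\,(A^+-\widetilde A)+\chi_-'\,(A^--\widetilde A)\le o(1).\]
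Fix $r$ so that the right-hand side is at most $\epsilon$. Define $G'$ on $D_\theta$ by
\[G'(\theta,y,W_y)=-\partial_\theta W,\]
and put $G'=G$ outside $D_\theta$. Then $G'\ge G-\epsilon$. We have $G'=G$ near $\partial D_\theta$, and for $\theta$ near $0$ and $P$. So $G'$ extends to a smooth $T$-invariant function on $\Omega$.

Differentiating the definition of $G'$ in $x$ and in $y$ shows that the maps~\eqref{eq:gen} generated by $W$ form the flow of $G'$, and that $W$ is the action of its orbits. For $\theta\ge P-\delta$ we have $W=A^-$. Hence the orbit of $G'$ starting at $(x,\eta^0)\in D_0$ ends as an orbit of $G$ with
\[y(P)=-x,\qquad \eta(P)=A^-_x=-\eta^0,\]
and its total action is $c/k$. Orbits outside $D_\theta$ lie in the collar and are unchanged. This completes the proof.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:model}}]
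Take $X$ from Proposition~\ref{prop:tube}, and $N$ from Section~\ref{sec:twist}. Let $\vartheta=d\theta$ on $N$. Extend it over $\{\rho<r_1/2\}$ by interpolating, with a cut-off function of $\rho$, between $d\phi_2$ and $d\phi_1$. Then $\vartheta$ is positive on the Reeb field, so $\vartheta\wedge d\alpha>0$.

Given $\epsilon$, let $G'$ be as in Proposition~\ref{prop:periodic}. The function $u=G-G'\le\epsilon$ descends to $N$, and extends by zero to $Y$. On $\widetilde N$ we have
\[\alpha'=\eta\,dy-G'd\theta+dS.\]
So on $N$ the kernel of $d\alpha'$ is spanned by the vector field $V$ given by the flow of $G'$, with $d\theta(V)=1$. All its orbits close up at time $kP=1$, and have action $c$. Near $\partial N$ one has $V=\partial_{\phi_1}+\partial_{\phi_2}$. This formula extends $V$ over the remaining solid torus, where the orbits again have minimal period $1$ and action $f(\rho)+\rho=c$.
\end{proof}

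It remains to turn the periodic flow into a ball. As in~\cite{or}, we use the theorem of Gromov and McDuff~\cite[Theorem 9.4.2]{ms}.

\begin{thm}\label{thm:gm}
Let $M$ be a connected symplectic four-manifold without symplectic spheres of self-intersection $-1$. Suppose that $M_0\subset M$ is compact, and that $\Phi$ is a symplectomorphism from $M\setminus M_0$ onto the complement of a compact star-shaped set in $\C^2$. Then, for every neighborhood of $M_0$, there is a symplectomorphism $M\to\C^2$ that agrees with $\Phi$ outside this neighborhood.
\end{thm}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}}]
Since $c_G\le c_Z$, Theorem~\ref{thm:aek}(c) reduces the claim to $c_G(K)\ge c(K)$. Both sides are continuous in the Hausdorff metric. A $k$-symmetric convex body is a limit of smooth uniformly convex ones, which can be made $k$-symmetric by averaging support functions. So we may assume that $K$ is smooth and uniformly convex. Fix $\kappa>1$, let $c=c(K)$, and apply Theorem~\ref{thm:model}.

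On $Y\times\R$, with second coordinate $h$, consider the form $\omega=d(\alpha+h\vartheta)$. Since
\[\omega^2=2\,dh\wedge\vartheta\wedge(d\alpha+h\,d\vartheta),\]
it is symplectic on $N\times\R$, and on $\{|h|<2h_0\}$ for small $h_0>0$. By the neighborhood theorem for hypersurfaces, we may choose $h_0$ so that $\{|h|<2h_0\}$ is symplectomorphic to a neighborhood of $Y$ in the interior of $\kappa X$. Here $\{h=0\}$ corresponds to $Y$, and $h>0$ to the outside of $X$. Now take the function $u$ corresponding to some $\epsilon<h_0$. Then $\omega$ is symplectic on a neighborhood of
\[E=\{u\le h\le h_0\}\cong S^3\times[0,1].\]

On the lower boundary $\{h=u\}\cong Y$, the form $\omega$ restricts to $d\alpha'$. Average $\alpha'$ over the circle action, which we normalize to have period $1$. The result has the same differential, and takes the value $c$ on $V$. It is therefore a contact form on $S^3$ whose Reeb orbits all have minimal period $c$. By Moser's argument on the orbit space, any such form is strictly contactomorphic to the standard form on $\partial B(c)$; see~\cite{abhs}. Since $\omega(\partial_h,V)=\vartheta(V)>0$, the direction $\partial_h$ corresponds to the outer side of the ball. So we can glue $B(c)$ symplectically to the lower boundary of $E$. To the upper boundary we glue the part of $\C^2$ that lies outside the hypersurface $\{h=h_0\}$.

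The resulting symplectic manifold $M$ has $H_2(M)=0$. Outside a compact set containing $B(c)$, it is identified with $\C^2\setminus\kappa X$. By Theorem~\ref{thm:gm}, there is a symplectomorphism $M\to\C^2$ that is the identity on $\C^2\setminus\kappa^2X$. Consequently
\[B(c)\hookrightarrow\kappa^2X\subset\kappa^3K .\]
Letting $\kappa\to1$ gives $c_G(K)\ge c$, and the proof is complete.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{cor:vol}}]
Symplectic embeddings preserve volume, and the ball $B(a)$ has volume $a^2/2$. The claim now follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abhs} A. Abbondandolo, B. Bramham, U. L. Hryniewicz and P. A. S. Salom\~ao, \emph{Sharp systolic inequalities for Reeb flows on the three-sphere}, Invent. Math. 211 (2018), 687--778.

\bibitem{aek} A. Abbondandolo, O. Edtmair and J. Kang, \emph{On closed characteristics of minimal action on a convex three-sphere}, arXiv:2412.01777.

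\bibitem{ak} A. Akopyan and R. Karasev, \emph{Bounding symplectic capacities from below}, arXiv:1801.00242.

\bibitem{ch} J. Chaidez and M. Hutchings, \emph{Computing Reeb dynamics on four-dimensional convex polytopes}, J. Comput. Dyn. 8 (2021), 403--445.

\bibitem{ct} J. Chaidez and S. Tanny, \emph{The Pu inequality and the Viterbo conjecture with finite symmetry}, arXiv:2610.31906.

\bibitem{clarke} F. H. Clarke, \emph{A classical variational principle for periodic Hamiltonian trajectories}, Proc. Amer. Math. Soc. 76 (1979), 186--188.

\bibitem{edtmair} O. Edtmair, \emph{Disk-like surfaces of section and symplectic capacities}, Geom. Funct. Anal. 34 (2024).

\bibitem{ekeland} I. Ekeland, \emph{Convexity Methods in Hamiltonian Mechanics}, Springer, 1990.

\bibitem{fs} A. Fathi and A. Siconolfi, \emph{Existence of $C^1$ critical subsolutions of the Hamilton--Jacobi equation}, Invent. Math. 155 (2004), 363--388.

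\bibitem{fried} D. Fried, \emph{The geometry of cross sections to flows}, Topology 21 (1982), 353--371.

\bibitem{gromov} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.

\bibitem{ghr} J. Gutt, M. Hutchings and V. G. B. Ramos, \emph{Examples around the strong Viterbo conjecture}, J. Fixed Point Theory Appl. 24 (2022).

\bibitem{hko} P. Haim-Kislev and Y. Ostrover, \emph{A counterexample to Viterbo's conjecture}, arXiv:2405.16513.

\bibitem{hwz} H. Hofer, K. Wysocki and E. Zehnder, \emph{The dynamics on three-dimensional strictly convex energy surfaces}, Ann. of Math. 148 (1998), 197--289.

\bibitem{ivanov} S. Ivanov, \emph{Filling minimality of Finslerian 2-discs}, arXiv:0910.2257.

\bibitem{ms} D. McDuff and D. Salamon, \emph{$J$-holomorphic Curves and Symplectic Topology}, second ed., Amer. Math. Soc., 2012.

\bibitem{mrv} A. Melo, V. G. B. Ramos and A. Vicente, \emph{Symplectic capacities of $S^1$-invariant dynamically convex domains in $\R^4$}, arXiv:2606.02452.

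\bibitem{moser} J. Moser, \emph{Monotone twist mappings and the calculus of variations}, Ergodic Theory Dynam. Systems 6 (1986), 401--413.

\bibitem{openai} OpenAI, \emph{Symplectic balls in symmetric polar products}, preprint, 2026, github.com/openai/math.

\bibitem{or} Y. Ostrover and V. G. B. Ramos, \emph{Symplectic embeddings of the $\ell_p$-sum of two discs}, arXiv:1911.06062.

\bibitem{viterbo} C. Viterbo, \emph{Metric and isoperimetric problems in symplectic geometry}, J. Amer. Math. Soc. 13 (2000), 411--431.

\end{thebibliography}

\end{document}
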